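\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Kn}{\mathcal K^n}
\newcommand{\one}{\mathbf 1}
\newcommand{\fconvf}{\mathrm{Conv}(\R^n;\R)}
\newcommand{\fconvcd}{\mathrm{Conv}_{\mathrm{cd}}(\R^n)}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\PVal}{\mathrm{PVal}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\DC}{\mathrm{DC}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\vol}{vol}

\title{Extension of polynomial valuations\\ to definable sets and functions}
\author{Claude}
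\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that every continuous polynomial valuation on convex bodies, in particular every continuous translation invariant valuation, extends to all bounded sets that are definable in an o-minimal structure. This includes all compact semialgebraic and subanalytic sets, and no smoothness of the valuation is required. Likewise, continuous polynomial valuations on convex functions extend to all definable locally Lipschitz functions. The proofs rest on two structure theorems. Every definable Lipschitz function is a difference of convex functions, and every bounded definable set is, in the sense of Euler calculus, a finite signed sum of differences of convex bodies. The extension theorem fails for domains with $C^\infty$ boundary and for non-polynomial valuations.

\bigskip
\noindent{\bf 2020 AMS subject classification:} 52B45, 26B25, 03C64, 32B20, 53C65\\
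{\bf Keywords:} valuation, convex body, difference of convex functions, o-minimal structure, Euler calculus, normal cycle
\end{abstract}

\section{Introduction}

A map $\mu$ from a family of sets to a real vector space is a valuation if
\[
\mu(X\cup Y)+\mu(X\cap Y)=\mu(X)+\mu(Y)
\]
whenever all four sets belong to the family. For functions, union and intersection are replaced by the pointwise maximum $\vee$ and minimum $\wedge$. The structure theory of these functionals has been developed on the space $\Kn$ of convex bodies in $\Rn$ (see \cite{Alesker01} and \cite[Chapter 6]{Schneider}) and, more recently, on spaces of convex functions \cite{CLM,KnoerrLocal,KU}. The classical examples, such as volume, surface area, and Euler characteristic, make sense far beyond these domains. One would like to know whether this is an accident of the examples or a property of continuous valuations in general.

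For general continuous valuations, the known extension theorems stay close to convexity. Groemer \cite{Groemer} extended them to finite unions of convex bodies. Knoerr and Ulivelli \cite{KU} showed that the support of a continuous polynomial valuation decides to which cones of convex functions it extends, and they found its maximal extension among these cones. Much more is possible for \emph{smooth} valuations, that is, those of the form
\begin{equation}\label{eq:smooth}
\mu(K)=\int_K p(x)\,dx+\int_{N(K)}\omega .
\end{equation}
Here $p$ is a smooth function, $\omega$ is a smooth $(n-1)$-form on $\Rn\times\Sn$, and $N(K)$ is the normal cycle of $K$. Normal cycles exist for sets of positive reach \cite{Zahle}, for subanalytic and definable sets \cite{Fu,Bernig}, and for further classes \cite{PR}, so \eqref{eq:smooth} defines $\mu$ on all of these sets. This is the basis of Alesker's theory of valuations on manifolds \cite{Alesker06}. In that theory a subanalytic set acts as a functional on smooth valuations; see \cite{BL} for recent work on these functionals.

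Smoothness is a serious restriction. The representation \eqref{eq:smooth} is available on a dense subspace of the polynomial valuations \cite{HK}, but even valuations with large symmetry groups require singular integrals \cite{CLM,KnoerrZonal}. Density does not help by itself, since convergence on convex bodies gives no evident control of the forms. Neither does Groemer's theorem, since a saddle surface shares no open piece with the boundary of a finite union of convex bodies.

In this article, we remove the smoothness assumption for all polynomial valuations. We first state the result in the most familiar case. Let $\Val(\Rn)$ be the Banach space of real-valued, continuous, translation invariant valuations on $\Kn$, normed by the supremum over the convex bodies in the unit ball. The valuations \eqref{eq:smooth} with translation invariant $p$ and $\omega$ form a subspace $\Val^\infty(\Rn)$, which is dense by Alesker's theorem \cite{Alesker01}.

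\begin{theorem}\label{thm:Val}
Let $X\subset\Rn$ be a compact subanalytic set. There exist $K_1,\dots,K_m\in\Kn$ and integers $c_1,\dots,c_m$ such that
\[
\mu(X)=c_1\mu(K_1)+\dots+c_m\mu(K_m)\quad\text{for all }\mu\in\Val^\infty(\Rn).
\]
Hence $\mu\mapsto\mu(X)$ has a unique continuous extension to $\Val(\Rn)$. In this way every $\mu\in\Val(\Rn)$ extends to a valuation on all compact subanalytic sets.
\end{theorem}

The theorem applies, for instance, to every compact domain with real analytic boundary. We will see that for $n\ge3$ it is false for domains with $C^\infty$ boundary.

\subsection{Main results}

Fix an o-minimal structure on the real field \cite{vdD,vdDM}. Its sets and functions are called \emph{definable}. The reader may think of semialgebraic sets or of the structure $\R_{\mathrm{an}}$, which contains all compact subanalytic sets. A family $(X_a)$ with parameter $a$ in a definable set is definable if $\{(a,x):x\in X_a\}$ is definable, and similarly for functions. Everything in this article follows from the next result, which does not involve valuations.

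\begin{theorem}\label{thm:DC}
Every definable Lipschitz function $f:\Rn\to\R$ is the difference of two convex Lipschitz functions. If $f$ ranges over a definable family with a common Lipschitz constant, then the convex functions can be chosen with a common Lipschitz constant.
\end{theorem}

For example, the distance function of every non-empty definable set is a difference of convex functions. The study of such differences goes back to Alexandrov \cite{Alexandrov} and Hartman \cite{Hartman}. Theorem \ref{thm:DC} is classical for piecewise affine functions, and for $n=1$ it follows from the piecewise monotonicity of $f'$. We are not aware of an earlier proof in general dimension, even for semialgebraic functions.

The counterpart for sets is stated in terms of the o-minimal Euler characteristic $\chi$. Let $\CF(\Rn)$ be the group generated by the indicator functions $\one_X$ of bounded definable sets. For $\varphi\in\CF(\Rn)$ and $h:\Rn\to\R$ define functions on $\Rn\times\R$ by
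\[
R_\varphi(\xi,t)\coloneqq\int_{\{x:\langle\xi,x\rangle\ge t\}}\varphi\,d\chi,\qquad
[h](\xi,t)\coloneqq\begin{cases}1&t\le h(\xi),\\0&t>h(\xi).\end{cases}
\]
We write $R_X$ for $R_{\one_X}$. The function $R_\varphi$ determines $\varphi$, and $R_K=[h_K]$ for a definable convex body $K$ with support function $h_K$.

\begin{theorem}\label{thm:decomposition}
For every bounded definable set $X\subset\Rn$ there exist $K_1,\dots,K_m,L\in\Kn$ and signs $\epsilon_1,\dots,\epsilon_m\in\{\pm1\}$ such that
\begin{equation}\label{eq:decomposition}
R_X=\sum_{i=1}^m\epsilon_i\,[h_{K_i}-h_L].
\end{equation}
If $X$ ranges over a definable family of subsets of a fixed ball, then $m$ can be chosen bounded, and all bodies can be chosen in a fixed ball.
\end{theorem}

For subanalytic sets this has a direct geometric meaning.

\begin{corollary}\label{cor:convolution}
For every compact subanalytic set $X\subset\Rn$ there exist signs $\epsilon_i$ and convex bodies $K_1,\dots,K_m,L$, definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, such that
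\[
\chi\big(X\cap(x-L)\big)=\sum_{i=1}^m\epsilon_i\one_{K_i}(x)\quad\text{for all }x\in\Rn.
\]
\end{corollary}

Thus a single Euler convolution turns $X$ into a finite combination of convex bodies. This carries the convex chains and virtual polytopes of Pukhlikov and Khovanski\u{\i} \cite{PK} from polyhedra over to subanalytic sets.

Let $V$ be a real Hausdorff topological vector space. We write $\PVal_d(\Rn,V)$ for the space of continuous valuations $\mu:\Kn\to V$ for which every map $x\mapsto\mu(K+x)$ is a polynomial of degree at most $d$. Push-forward and convolution with respect to $\chi$ are denoted by $T_*$ and $*$.

\begin{theorem}\label{thm:sets}
To every $\mu\in\PVal_d(\Rn,V)$ one can assign an additive map $\tilde\mu:\CF(\Rn)\to V$, linear in $\mu$ and independent of $d$, such that the following holds for $\tilde\mu(X)\coloneqq\tilde\mu(\one_X)$.
\begin{enumerate}[label=\rm(\roman*),itemsep=0pt]
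\item $\tilde\mu(K)=\mu(K)$ for all definable $K\in\Kn$, and $x\mapsto\tilde\mu(X+x)$ is a polynomial of degree at most $d$ for all bounded definable $X$.
\item For every definable family of subsets of a fixed ball and every $d$ there is a constant $C$ with the following property. For each member $X$ there are convex bodies $A_j$ in the ball of radius $C$ about the origin and integers $c_j$ with $\sum_j|c_j|\le C$ such that $\tilde\mu(X)=\sum_jc_j\mu(A_j)$ for all $\mu\in\PVal_d(\Rn,V)$.
\item If $X_1,X_2,\dots$ belong to such a family, $\varphi\in\CF(\Rn)$, and $R_{X_k}\to R_\varphi$ almost everywhere, then $\tilde\mu(X_k)\to\tilde\mu(\varphi)$.
\item Let $T:\R^l\to\Rn$ be linear, let $A\in\Kn$ be definable, and put $\nu(K)=\mu(TK+A)$. Then $\tilde\nu(\varphi)=\tilde\mu((T_*\varphi)*\one_A)$ for all $\varphi\in\CF(\R^l)$.
\item If $\mu$ is given by \eqref{eq:smooth}, where $p$ and the coefficients of $\omega$ are polynomials in $x\in\Rn$ of bounded degree, then $\tilde\mu(X)$ is given by the same formula for all compact definable $X$.
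\end{enumerate}
\end{theorem}

Theorem \ref{thm:Val} is the case $d=0$ of (ii) and (v). By (ii), the values of a continuous polynomial valuation on semialgebraic subsets of the unit ball are bounded in terms of the number and the degrees of the defining polynomials. By (iii), its value on a compact singular set is the limit of its values on shrinking tubular neighbourhoods. Applying (ii), (iv), and (v) to the volume gives
\[
\int_{\Rn}\chi\big(X\cap(x-A)\big)\,dx=\sum_jc_j\vol(A_j+A)
\]
simultaneously for all definable convex bodies $A$, however complicated.

We turn to functions. Let $\fconvf$ be the cone of finite convex functions with the topology of locally uniform convergence. As in \cite{KU}, $\PV_d(\fconvf,V)$ consists of the continuous valuations $Z$ for which every map $\ell\mapsto Z(f+\ell)$ on the space of affine functions is a polynomial of degree at most $d$. For an open set $U\subset\Rn$, let $\DC(U)$ be the space of functions on $U$ that agree on each compact subset with a difference of two elements of $\fconvf$. A test function $\phi\in C_c^\infty(\Rn)$ defines the valuation $Z_\phi(f)=\int\phi f\,dx$, which belongs to $\PV_1(\fconvf,\R)$.

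\begin{theorem}\label{thm:functions}
Let $V$ be a locally convex space with a continuous norm, $Z\in\PV_d(\fconvf,V)$, and let $U$ be an open set containing $\supp Z$. There is a unique map $\tilde Z:\DC(U)\to V$ that satisfies $\tilde Z(f|_U)=Z(f)$ for $f\in\fconvf$, is a polynomial on every line in $\DC(U)$, and depends only on the germ of its argument along $\supp Z$. It is a valuation on the lattice $\DC(U)$ and is polynomial of degree at most $d$. Moreover:
\begin{enumerate}[label=\rm(\alph*),itemsep=0pt]
\item $\DC(U)$ contains every locally Lipschitz function on $U$ whose restrictions to closed cubes are definable.
\item A continuous function $f$ on $U$ belongs to $\DC(U)$ if and only if, for every compact $A\subset U$, the map $Z_\phi\mapsto\int\phi f\,dx$ is continuous on $\{Z_\phi:\supp\phi\subset A\}$ with respect to uniform convergence on compact subsets of $\fconvf$.
\end{enumerate}
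\end{theorem}

By (b), $\DC(U)$ is the largest space of continuous functions to which all these valuations extend in a way that is continuous in the valuation and preserves the integrals $Z_\phi$. By (a), a definable function belongs to this maximal domain if and only if it is locally Lipschitz. In particular, the extension in \cite[Corollary 1.8]{KU}, which is maximal among cones of convex functions, can be continued far beyond them.

Finally, neither definability nor polynomiality can be dropped from Theorem \ref{thm:sets}.

\begin{theorem}\label{thm:sharp}
In each of the following cases there are smooth valuations $\mu_k$ that converge to $0$ uniformly on bounded subsets of $\Kn$ and satisfy $\mu_k(X)=1$ for all $k$.
\begin{enumerate}[label=\rm(\alph*),itemsep=0pt]
\item $n\ge2$ and $X=\{x\in\Rn:1\le|x|\le2\}$.
\item $n\ge3$ and $X$ is a suitable compact domain with $C^\infty$ boundary. In this case the $\mu_k$ can be chosen in $\Val^\infty(\Rn)$.
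\end{enumerate}
\end{theorem}

\subsection{Plan of the article}

Section \ref{sec:prelim} contains the background on definable sets, differences of convex functions, and valuations. Theorem \ref{thm:DC} is proved in Section \ref{sec:DC}. Theorem \ref{thm:decomposition} and Corollary \ref{cor:convolution} are deduced from it in Section \ref{sec:decomposition}. The extension theorems follow in Section \ref{sec:extension}, and Section \ref{sec:sharp} contains the examples for Theorem \ref{thm:sharp}. In Section \ref{sec:dual} we treat valuations that are polynomial under translations of the epi-graph, which extend even to discontinuous functions.

\section{Preliminaries}\label{sec:prelim}

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean scalar product and norm, $\|\cdot\|$ for the operator norm, and $s_+=\max(s,0)$. For $z\in\Rn$ we put $z_{<i}=(z_1,\dots,z_{i-1})$. Our reference for convex bodies is \cite{Schneider}.

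\subsection{Definable sets}

The following facts can be found in \cite{vdD,vdDM}. A definable function is of class $C^2$ outside a closed nowhere dense set. The members of a definable family have a bounded number of connected components. For non-empty definable $X$ we have $\dim(\overline X\setminus X)<\dim X$. By Hardt's theorem, the target of a continuous definable map has a finite definable partition such that the map is a trivial fibration over each piece. A definable $\Lambda$-Lipschitz function $f$ on a set $A$ has the definable $\Lambda$-Lipschitz extension
\begin{equation}\label{eq:McShane}
z\mapsto\inf_{z'\in A}\big(f(z')+\Lambda|z-z'|\big).
\end{equation}

An \emph{$M$-cell} is a non-empty set of the form
\begin{equation}\label{eq:cell}
D=\{z\in\Rn:\alpha_i(z_{<i})<z_i<\beta_i(z_{<i})\text{ for }i=1,\dots,n\}
\end{equation}
with definable $M$-Lipschitz functions $\alpha_i,\beta_i:\R^{i-1}\to\R$, in which any two points $z,z'$ are joined by a curve of length at most $M|z-z'|$. We need the $L$-regular decomposition of Kurdyka \cite{Kurdyka} in the version with parameters due to Kurdyka and Parusi\'nski.

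\begin{theorem}[\cite{KP} Proposition 1.4]\label{thm:KP}
There is a constant $M$, depending only on $n$, with the following property. Let $(Y_a^0),\dots,(Y_a^k)$ be definable families that partition a fixed open ball in $\Rn$ for every $a$. Then there are finitely many definable families $(D^i_a)$, indices $j(i)$, and orthogonal maps $O_i$ such that for every $a$ the union of the sets $D_a^i$ is dense in the ball, $D_a^i\subset Y_a^{j(i)}$, and $O_iD_a^i$ is empty or an $M$-cell.
\end{theorem}

Here we have kept only the open cells of the decomposition in \cite{KP}. Their bounding functions have uniformly bounded derivatives on quasi-convex sets. They are therefore uniformly Lipschitz, and \eqref{eq:McShane} extends them to definable families of functions on $\R^{i-1}$. It will be essential that $M$ does not depend on the given partition.

The o-minimal Euler characteristic $\chi$ is additive on disjoint unions, multiplicative on products, and zero on half-open intervals. On compact sets it agrees with the homological Euler characteristic. On a definable family it is a definable function of the parameter with finitely many values. Integration with respect to $\chi$ satisfies Fubini's theorem, and one sets
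\[
T_*\varphi(y)=\int_{T^{-1}(y)}\varphi\,d\chi,\qquad (\varphi*\psi)(x)=\int\varphi(y)\psi(x-y)\,d\chi(y).
\]
For a linear map $T$ and a definable convex body $A$, Fubini's theorem gives
\begin{equation}\label{eq:rules}
R_{T_*\varphi}(\xi,t)=R_\varphi(T^*\xi,t),\qquad R_{\varphi*\one_A}(\xi,t)=R_\varphi(\xi,t-h_A(\xi)).
\end{equation}
Since closed hemispheres have Euler characteristic $1$, it also gives
\begin{equation}\label{eq:inversion}
\int_{\Sn}R_\varphi(\xi,\langle\xi,x\rangle)\,d\chi(\xi)=R_\varphi(0,0)+(-1)^{n-1}\varphi(x).
\end{equation}
This variant of Schapira's inversion formula \cite{Schapira} shows that $R_\varphi$ determines $\varphi$.

\subsection{Differences of convex functions}

A function $u$ \emph{controls} $f$ on a convex set if $u+f$ and $u-f$ are convex there. In this case $u$ is convex, and $f=(u+f)-u$ is a difference of convex functions. The next lemma is a special case of the mixing lemma of Vesel\'y and Zaj\'i\v cek \cite[Lemma 4.8]{VZ}. For definable functions the proof is short.

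\begin{lemma}\label{lem:mixing}
Let $f,F_1,\dots,F_r$ be continuous definable functions on an open ball such that $f(z)\in\{F_1(z),\dots,F_r(z)\}$ for all $z$. If $u_i$ controls $F_i$ for each $i$, then $f$ is controlled by
\[
u=\sum_{i,j=1}^r\big(u_i+u_j+|F_i-F_j|\big).
\]
\end{lemma}
\begin{proof}
Each summand is the maximum of the two convex functions $(u_i\pm F_i)+(u_j\mp F_j)$. Restrict all functions to a line. By o-minimality, the domain splits into finitely many intervals, on each of which $f$ equals some $F_i$. Since $u-u_i$ is convex, $u\pm f$ is convex on each interval.

Suppose that $f=F_i$ to the left and $f=F_j$ to the right of a point $s$. Write $\Delta g=g'_+(s)-g'_-(s)$ and $G=F_j-F_i$. Then $G(s)=0$, so $\Delta|G|=|G'_+(s)|+|G'_-(s)|$. Therefore
\[
|\Delta f|=|\Delta F_j+G'_-(s)|\le\Delta u_j+\Delta|G|\le\Delta u .
\]
Hence the derivatives of $u\pm f$ do not jump downwards, and both functions are convex.
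\end{proof}

\subsection{Polynomial valuations and normal cycles}

We regard $\mu\in\PVal_d(\Rn,V)$ as a map on the cone of support functions. It is then a valuation with respect to $\vee$ and $\wedge$. For this it suffices to see that $K\cup L$ is convex whenever $h_K\wedge h_L$ is convex. Otherwise we may assume that the origin lies in the convex hull of $K\cup L$ but in neither body. Then $h_K\vee h_L\ge0$, and there are $\xi,\eta$ with $h_K(\xi)<0$ and $h_L(\eta)<0$. On the segment $[\xi,\eta]$ the convex function $h_K\wedge h_L$ is negative and $h_K-h_L$ changes sign. At a zero of $h_K-h_L$ we get $h_K\vee h_L<0$, a contradiction.

\begin{theorem}[\cite{PK}; \cite{KU} Theorems 1.3 and 2.11]\label{thm:poly}
Let $\Gamma$ be the cone of support functions and $Z\in\PVal_d(\Rn,V)$, or let $\Gamma=\fconvf$ and $Z\in\PV_d(\Gamma,V)$. For $f,g\in\Gamma$, the map $t\mapsto Z(f+tg)$, $t\ge0$, is a polynomial of degree at most $n+d$.
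\end{theorem}

Indeed, this is the homogeneous decomposition of the valuation $Z(f+\cdot)$. About the support we only need the following.

\begin{theorem}[\cite{KU} Theorem 4.6 and Proposition 4.9]\label{thm:support}
Let $V$ be a locally convex space with a continuous norm and $Z\in\PV_d(\fconvf,V)$. Then $\supp Z\subset\Rn$ is compact, and $Z(f)=Z(g)$ whenever $f$ and $g$ agree near $\supp Z$.
\end{theorem}

Let $n\ge2$ and let $\pi:\Rn\times\Sn\to\Sn$ be the projection. A \emph{Legendrian cycle} is a compactly supported integral $(n-1)$-current on $\Rn\times\Sn$ without boundary that annihilates all multiples of the contact form $\langle\xi,dx\rangle$. Its slices $\langle T,\pi,\xi\rangle$ are finite integer combinations of point masses for almost all $\xi$.

\begin{theorem}[\cite{Fu}; see also \cite{Bernig,PR}]\label{thm:Fu}
Let $X\subset\Rn$ be compact and definable. Then $N(X)$ is the only Legendrian cycle $T$ such that, for almost all $(\xi,t)\in\Sn\times\R$, the slice $\langle T,\pi,\xi\rangle$ gives total weight $R_X(\xi,t)$ to the set $\{(x,\xi):\langle\xi,x\rangle\ge t\}$.
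\end{theorem}

\section{Definable Lipschitz functions}\label{sec:DC}

We prove Theorem \ref{thm:DC} by induction on the dimension. On suitable cells there is a direction $v$ such that both the boundary of the cell and the level sets of $\partial_vf$ are Lipschitz graphs over $v^\perp$. We then recover $f$ by integrating over these level sets. Since they form a family, the induction has to be carried out for families even if one is interested in a single function.

Let $M$ be the constant from Theorem \ref{thm:KP}, and consider the non-empty open cone
\[
W\coloneqq\{w\in\Rn:w_i>M|w_{<i}|\text{ for }i=1,\dots,n\}.
\]

\begin{lemma}\label{lem:direction}
There is $\kappa>0$, depending only on $n$, with the following property. For every symmetric matrix $Q$ with $\|Q\|=1$ there are a unit vector $v$ and a sign $\sigma$ such that
\[
w\in W\quad\text{and}\quad\sigma\langle Hv,w\rangle\ge0
\]
whenever $|w-v|<\kappa$ and $H$ is a symmetric matrix with $\big\|H-\|H\|Q\big\|\le\kappa\|H\|$.
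\end{lemma}
\begin{proof}
Fix a closed spherical cap $S\subset W\cap\Sn$ with non-empty interior in $\Sn$. Then $Q\mapsto\max_{v\in S}|\langle Qv,v\rangle|$ is a norm on symmetric matrices. Choose $\kappa$ so small that this norm is at least $2\kappa\|Q\|$ and that the $\kappa$-neighbourhood of $S$ lies in $W$. Pick $v\in S$ and $\sigma$ with $\sigma\langle Qv,v\rangle\ge2\kappa$. We may assume $\|H\|=1$, and then
\[
\sigma\langle Hv,w\rangle\ge\sigma\langle Qv,v\rangle-\|H-Q\|-|w-v|\ge0.\qedhere
\]
\end{proof}

Given a unit vector $v$, we write the points of $\Rn$ as $x+yv$ with $x\in v^\perp$ and $y\in\R$.

\begin{lemma}\label{lem:layers}
Let $D$ be an $M$-cell, and let $f:\Rn\to\R$ be definable, $1$-Lipschitz, and of class $C^2$ on $D$. Let $v$ be a unit vector such that every $w$ with $|w-v|<\kappa$ lies in $W$ and satisfies $\partial_w\partial_vf\ge0$ on $D$. Then there are $\kappa^{-1}$-Lipschitz functions $\theta$ and $\theta_t$, $t\in[-1,1]$, on $v^\perp$ such that
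\begin{equation}\label{eq:layers}
F(x+yv)\coloneqq f(x+\theta(x)v)+\theta(x)-y+\int_{-1}^1\big(y-\theta_t(x)\big)_+\,dt
\end{equation}
agrees with $f$ on $D$. If $f$ and $D$ vary in definable families, then so do $\theta$, $\theta_t$, and $F$, with $t$ as an additional parameter.
\end{lemma}
\begin{proof}
In the notation of \eqref{eq:cell}, we have $D=D^+\cap D^-$, where
\[
D^+=\{z:z_i>\alpha_i(z_{<i})\text{ for all }i\},\qquad D^-=\{z:z_i<\beta_i(z_{<i})\text{ for all }i\}.
\]
Along a direction $w\in W$, the functions $z_i-\alpha_i(z_{<i})$ and $z_i-\beta_i(z_{<i})$ increase at a rate of at least $w_i-M|w_{<i}|>0$. Put $\Sigma=\{x+yv:|x|<\kappa y\}$, which is contained in $W$. It follows that
\[
D^++\Sigma\subset D^+,\qquad D^--\Sigma\subset D^-.
\]
Moreover, $x+yv$ lies in $D^+\setminus D^-$ for large $y$ and outside $D^+$ for large $-y$.

Put $g=\partial_vf$ on $D$, so that $|g|\le1$, and define
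\[
E_t\coloneqq\{z\in D:g(z)>t\}\cup(D^+\setminus D^-),\qquad t\in[-1,1].
\]
We claim that $E_t+\Sigma\subset E_t$. Let $z\in E_t$ and $w\in\Sigma$. Then $z+w\in D^+$, so we are done unless $z+w\in D^-$. In that case the whole segment $[z,z+w]$ lies in $D^+\cap D^-=D$. Since $\partial_wg\ge0$ on $D$, we get $g(z+w)\ge g(z)>t$, which proves the claim.

Now set
\[
\theta(x)\coloneqq\inf\{y:x+yv\in D^+\},\qquad\theta_t(x)\coloneqq\inf\{y:x+yv\in E_t\}.
\]
These functions are finite and satisfy $\theta\le\theta_t\le\theta_1$. Because $D^+$ and $E_t$ are stable under adding $\Sigma$, the functions are $\kappa^{-1}$-Lipschitz, and the sets contain all points strictly above the respective graphs.

Let $x+yv\in D$. Then $x+sv\in D$ for $\theta(x)<s\le y$, and the set of these $s$ with $g(x+sv)>t$ has length $(y-\theta_t(x))_+$. As $g=-1+\int_{-1}^1\one_{\{g>t\}}\,dt$, Fubini's theorem yields
\[
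f(x+yv)-f(x+\theta(x)v)=\int_{\theta(x)}^yg(x+sv)\,ds=\theta(x)-y+\int_{-1}^1\big(y-\theta_t(x)\big)_+\,dt .
\]
Thus $F=f$ on $D$.

The definability of $\theta$ and $\theta_t$ is clear. The points with $\theta(x)<y<\theta_1(x)$ lie in $D$. As a function of $y$, $F$ has slope $-1$ below $\theta(x)$ and slope $1$ above $\theta_1(x)$. Hence $F(x+yv)=f(x+y'v)+|y-y'|$, where $y'$ is the point of $[\theta(x),\theta_1(x)]$ closest to $y$. So $F$ is definable as well.
\end{proof}

We say that a family $(u_a)$ of functions on $\Rn$ is of \emph{integral type} if
\[
u_a(z)=\int_{[-1,1]^n}G(a,z,s)\,ds,
\]
where $G$ is definable, $G(a,0,s)=0$, and the functions $G(a,\cdot,s)$ have a common Lipschitz constant. Finite sums of such families are again of integral type. So is every definable family with a common Lipschitz constant, after subtracting the values at the origin.

\begin{proposition}\label{prop:control}
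Let $(f_a)$ be a definable family of functions on $\Rn$ with a common Lipschitz constant. There is a family $(u_a)$ of integral type such that $u_a$ controls $f_a$ on the open unit ball for every $a$.
\end{proposition}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. We may assume that the Lipschitz constant is $1$. Choose symmetric matrices $Q_1,\dots,Q_k$ of norm $1$ such that every symmetric matrix of norm $1$ is within distance $\kappa$ of one of them. Let $Y_a^0$ be the set of points of the open unit ball near which $f_a$ is not of class $C^2$. Assign each remaining point $z$ to $Y_a^j$, where $j\ge1$ is the first index with
\[
\big\|D^2f_a(z)-\|D^2f_a(z)\|Q_j\big\|\le\kappa\|D^2f_a(z)\|.
\]
Apply Theorem \ref{thm:KP} to this partition. There is no circularity here, because $M$, and hence $\kappa$, depends only on $n$.

Fix one of the resulting families $(D_a^i)$ and consider the parameters for which $D^i_a$ is non-empty. Since $Y_a^0$ is nowhere dense, $j(i)\ge1$. In the coordinates given by $O_i$, Lemma \ref{lem:direction} provides $v$ and $\sigma$, independent of $a$, such that Lemma \ref{lem:layers} applies to $f=\sigma f_a$ and $D=D_a^i$. The functions
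\[
x\mapsto f(x+\theta(x)v)+\theta(x)\qquad\text{and}\qquad x\mapsto\theta_t(x)
\]
form definable families on $v^\perp\cong\R^{n-1}$, with parameters $a$ and $(a,t)$, and have common Lipschitz constants. By induction they are controlled on the open unit ball of $v^\perp$ by families $q_a$ and $q_{a,t}$ of integral type.

Put $\psi_t(x+yv)=(y-\theta_t(x))_+$. The function
\[
\psi_t+q_{a,t}=\max\big(y+q_{a,t}(x)-\theta_t(x),\;q_{a,t}(x)\big)
\]
is convex on the cylinder $\{|x|<1\}$. Hence $\psi_t+2q_{a,t}$ controls $\psi_t$ there. By \eqref{eq:layers},
\[
u_a^i(x+yv)\coloneqq q_a(x)+\int_{-1}^1\big(\psi_t(x+yv)-\psi_t(0)+2q_{a,t}(x)\big)\,dt
\]
controls $F_a^i\coloneqq\sigma F$ on this cylinder, which contains the open unit ball. If $D_a^i$ is empty, put $F_a^i=u_a^i=0$. Then $(u_a^i)$ is of integral type, $(F_a^i)$ is a definable family with a common Lipschitz constant, and $F_a^i=f_a$ on $D_a^i$.

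The union of the sets $D_a^i$ is dense in the unit ball. By continuity, $f_a(z)\in\{F_a^i(z)\}_i$ at every point of the ball. Lemma \ref{lem:mixing} now gives a function controlling $f_a$. After subtracting its value at the origin, we obtain a family of integral type.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DC}]
Apply Proposition \ref{prop:control} to the family $z\mapsto f_a(rz)/r$ with parameters $a$ and $r>0$, and let $u_{a,r}$ be the controlling functions. The functions $z\mapsto ru_{a,r}(z/r)$ vanish at the origin, have a Lipschitz constant independent of $a$ and $r$, and control $f_a$ on the open ball of radius $r$. By the Arzel\`a--Ascoli theorem, they converge locally uniformly along a sequence $r\to\infty$. The limit controls $f_a$ on $\Rn$.
\end{proof}

We do not know whether the convex functions in Theorem \ref{thm:DC} can always be chosen definable in the same structure as $f$. This will not be needed.

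\section{Decomposition of definable sets}\label{sec:decomposition}

Let $(X_a)$ be a definable family of compact subsets of the closed ball of radius $\rho$ about the origin. We usually omit the index $a$, and all constants are independent of it. The first lemma is a uniform version of Br\"ocker's theorem that the support function of a constructible function is Lipschitz \cite{Brocker}. We prove it by the interleaving argument used for the stability of persistent homology \cite{CEH}.

\begin{lemma}\label{lem:L1}
There is an integer $k$ such that each $R_X(\xi,\cdot)$ is a left-continuous step function with at most $k$ jumps and with values in $[-k,k]$, and
\begin{equation}\label{eq:L1}
\int_\R|R_X(\xi,t)-R_X(\eta,t)|\,dt\le16k^2\rho\,|\xi-\eta|\quad\text{for all }\xi,\eta\in\Rn.
\end{equation}
\end{lemma}
\begin{proof}
Put $X_{\xi,t}=\{x\in X:\langle\xi,x\rangle\ge t\}$. These sets form a definable family, so $R_X(\xi,t)=\chi(X_{\xi,t})$ is bounded. Apply Hardt's theorem to the map $(a,\xi,x)\mapsto(a,\xi,\langle\xi,x\rangle)$, where $x\in X_a$. It gives, for every $a$ and $\xi$, a bounded number of exceptional values such that $\langle\xi,\cdot\rangle:X\to\R$ is trivial over each complementary interval. Let $k$ bound both quantities.

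If $[s,t]$ contains no exceptional value, then $X_{\xi,t}$ is a deformation retract of $X_{\xi,s}$. For any $t$ and all $s<t$ close to $t$, the set $X_{\xi,s}\setminus X_{\xi,t}$ is definably homeomorphic to a product with $[s,t)$ and so has Euler characteristic $0$. This proves the first assertion.

Let $\delta=\rho|\xi-\eta|$. Then
\[
X_{\xi,t+2\delta}\subset X_{\eta,t+\delta}\subset X_{\xi,t}\subset X_{\eta,t-\delta}.
\]
Suppose that $[t-2\delta,t+2\delta]$ contains no exceptional value of $\xi$ or $\eta$. The composite of the first two inclusions and the composite of the last two then induce isomorphisms in homology. Hence so does the middle inclusion, and $R_X(\xi,t)=R_X(\eta,t+\delta)=R_X(\eta,t)$. The remaining $t$ form a set of measure at most $8k\delta$, on which the integrand in \eqref{eq:L1} is at most $2k$.
\end{proof}

\begin{lemma}\label{lem:sheets}
We have $R_X=\sum_{i=1}^m\epsilon_i[h_i]$, where $m$ is bounded, $\epsilon_i\in\{\pm1\}$, and the $h_i$ belong to a definable family of positively $1$-homogeneous functions on $\Rn$ with a common Lipschitz constant.
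\end{lemma}
\begin{proof}
Let $\Omega=\{\xi:|\xi|<2\}$. Write
\[
R_X(\xi,\cdot)=\sum_{j=1}^lc_j\one_{(-\infty,b_j(\xi)]}
\]
with $b_1(\xi)<\dots<b_l(\xi)$ and non-zero integers $c_j$. All these data depend definably on $(a,\xi)$, and $|b_j(\xi)|\le2\rho$ on $\Omega$. By Theorem \ref{thm:KP}, there is a bounded number of rotated $M$-cells with dense union in $\Omega$, on each of which $l$ and the $c_j$ are constant and the $b_j$ are of class $C^1$.

If $\xi$ lies in such a cell and $\eta$ is close to $\xi$, the left-hand side of \eqref{eq:L1} equals $\sum_j|c_j|\,|b_j(\xi)-b_j(\eta)|$. Thus $|\nabla b_j|\le16k^2\rho$, and $b_j$ is Lipschitz on the cell with constant $16k^2\rho M$. Extend all these functions by \eqref{eq:McShane} and truncate them at $\pm2\rho$. Add copies of the zero function so that their number is positive and independent of $a$, and rearrange them pointwise in increasing order. We obtain definable families $g_1\le\dots\le g_r$ with the same Lipschitz constant.

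For a dense set of $\xi\in\Omega$, the function $R_X(\xi,\cdot)$ equals $\chi(X)$ on $(-\infty,g_1(\xi)]$, vanishes on $(g_r(\xi),\infty)$, and has a constant value $e_j(\xi)$ on each non-empty interval $(g_j(\xi),g_{j+1}(\xi)]$. By \eqref{eq:L1} and left-continuity, the same holds for every $\xi\in\Omega$. Again by \eqref{eq:L1}, the integer $e_j$ is continuous, and hence locally constant, on $\{g_j<g_{j+1}\}$.

For an integer $e\in[-k,k]$, the set $U_{j,e}=\{\xi\in\Omega:g_j(\xi)<g_{j+1}(\xi),\ e_j(\xi)=e\}$ is therefore open, and $g_j=g_{j+1}$ on its boundary in $\Omega$. Define $g_{j,e}$ to be $g_{j+1}$ on $U_{j,e}$ and $g_j$ on the rest of $\Omega$. This function has the same Lipschitz constant, and on $\Omega\times\R$ we have
\[
R_X=\chi(X)[g_1]+\sum_{j=1}^{r-1}\sum_{e=-k}^ke\big([g_{j,e}]-[g_j]\big).
\]
Finally, replace each function $g$ in this formula by $h(\xi)=|\xi|g(\xi/|\xi|)$, with $h(0)=0$. These functions have a common Lipschitz constant on $\Rn$. Since $R_X(\lambda\xi,\lambda t)=R_X(\xi,t)$ for $\lambda>0$, the formula then holds for all $\xi\ne0$. For $\xi=0$ both sides equal $\chi(X)\one_{(-\infty,0]}$.
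\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomposition}]
Iterating the identity $\one_X=\one_{\overline X}-\one_{\overline X\setminus X}$ expresses $\one_X$ as an alternating sum of at most $n+1$ indicators of compact sets, which again vary in definable families. We may thus assume that $X$ is compact.

Let $h_1,\dots,h_m$ be as in Lemma \ref{lem:sheets}, and let $u$ be the sum of their controlling functions from Proposition \ref{prop:control}. Then $u$ and all $u+h_i$ are convex near the origin, with bounded Lipschitz constants. Their directional derivatives at the origin are support functions $h_L$ and $h_{K_i}$ of convex bodies in a fixed ball. As $h_i$ is positively $1$-homogeneous, $h_i=h_{K_i}-h_L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convolution}]
Carry out the preceding proof in $\R_{\mathrm{an}}$. The function $u$ is then a parametric integral of a globally subanalytic function. By the theorem of Comte, Lion, and Rolin \cite{CLR}, such an integral is a polynomial in globally subanalytic functions and their logarithms. So $u$ is definable in $\R_{\mathrm{an},\exp}$, which is o-minimal (see \cite{vdDM}), and hence so are $L$ and the $K_i$. Working in this structure, we obtain from \eqref{eq:rules} and \eqref{eq:decomposition} that
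\[
R_{\one_X*\one_L}=\sum_i\epsilon_i[h_{K_i}]=\sum_i\epsilon_iR_{K_i}.
\]
The claim follows from \eqref{eq:inversion}.
\end{proof}

\section{Extension results}\label{sec:extension}

Let $\Gamma$ and $Z$ be as in Theorem \ref{thm:poly}. Every $f\in\Gamma-\Gamma$ satisfies $f+u\in\Gamma$ for some $u\in\Gamma$, and we define
\begin{equation}\label{eq:extrapolation}
Z(f)\coloneqq\sum_{j=1}^{n+d+1}(-1)^{j-1}\binom{n+d+1}{j}Z(f+ju).
\end{equation}
This is the value at $t=0$ of the polynomial that equals $Z(f+tu)$ for $t\ge1$. Extending valuations to differences of support functions is a classical device; see \cite{GW}. What we need is part (c) of the next lemma.

\begin{lemma}\label{lem:lattice}
\leavevmode
\begin{enumerate}[label=\rm(\alph*),itemsep=0pt]
\item Formula \eqref{eq:extrapolation} does not depend on $u$. It defines an extension of $Z$ to $\Gamma-\Gamma$ that is a polynomial on every finite-dimensional subspace.
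\item $\Gamma-\Gamma$ is a lattice, and $Z$ is a valuation on it.
\item If $f_1,\dots,f_m\in\Gamma-\Gamma$ and signs $\epsilon_i$ satisfy $\sum_i\epsilon_i[f_i]=0$ almost everywhere, then $\sum_i\epsilon_iZ(f_i)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $g_1,\dots,g_r\in\Gamma$, the map $t\mapsto Z(\sum_it_ig_i)$ on $[0,\infty)^r$ is a polynomial of degree at most $n+d$ in each variable. By Lagrange interpolation it is the restriction of a polynomial $P$ on $\R^r$.

Suppose that $f+u$ and $f+u'$ lie in $\Gamma$. Then $Z(f+tu+t'u')$ is given by one polynomial for $t\ge1$, $t'\ge0$ and by another for $t\ge0$, $t'\ge1$. They agree for $t,t'\ge1$, hence at the origin. So \eqref{eq:extrapolation} is independent of $u$, and $u=0$ shows that it extends $Z$. Taking for $u$ a large multiple of $\sum_ig_i$ gives $Z(\sum_it_ig_i)=P(t)$ for all $t\in\R^r$.

(b) If $f+u,g+u\in\Gamma$, then $(f\vee g)+u\in\Gamma$, and $f\wedge g=f+g-(f\vee g)$. So $\Gamma-\Gamma$ is a lattice. Choose $u$ such that $(f\wedge g)+u\in\Gamma$ as well. For $t\ge1$,
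\[
Z((f\vee g)+tu)+Z((f\wedge g)+tu)=Z(f+tu)+Z(g+tu).
\]
By (a), this persists at $t=0$.

(c) Letting $t\to-\infty$ shows that the two signs occur equally often. We therefore have to compare tuples $(f_1,\dots,f_r)$ and $(g_1,\dots,g_r)$ with $\sum_i[f_i]=\sum_i[g_i]$ almost everywhere. Replacing a pair $(f_i,f_{i+1})$ by $(f_i\wedge f_{i+1},f_i\vee f_{i+1})$ changes neither $\sum_i[f_i]$ nor, by (b), $\sum_iZ(f_i)$. Performing this step for $i=1,\dots,r-1$, and repeating the whole pass $r$ times, sorts the values at every point. We may thus assume that $f_1\le\dots\le f_r$ and $g_1\le\dots\le g_r$. Then $f_i=g_i$ almost everywhere, and everywhere by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
By Theorem \ref{thm:decomposition}, every $\varphi\in\CF(\Rn)$ satisfies $R_\varphi=\sum_i\epsilon_i[h_i]$ for finitely many differences of support functions $h_i$. We put
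\begin{equation}\label{eq:definition}
\tilde\mu(\varphi)\coloneqq\sum_i\epsilon_i\,\mu(h_i).
\end{equation}
By Lemma \ref{lem:lattice}(c), this does not depend on the decomposition, even if the decomposition holds only almost everywhere. Consequently $\tilde\mu$ is additive. It is linear in $\mu$, and it is independent of $d$ because $\mu(h_i)$ is defined by polynomial extrapolation.

\smallskip
(ii) Combine Theorem \ref{thm:decomposition} with \eqref{eq:extrapolation} for $u=h_L$. The bodies $A_j$ are the sums $K_i+sL$ with $s=0,\dots,n+d$.

\smallskip
(iv) The valuation $\nu$ belongs to $\PVal_d(\R^l,V)$, and $\nu(h)=\mu(h\circ T^*+h_A)$ for support functions $h$. By Lemma \ref{lem:lattice}(a), this identity extends to their differences. If $R_\varphi=\sum_i\epsilon_i[h_i]$, then \eqref{eq:rules} gives $R_{(T_*\varphi)*\one_A}=\sum_i\epsilon_i[h_i\circ T^*+h_A]$, and the claim follows.

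\smallskip
(i) The first statement holds because $R_K=[h_K]$. For the second, (iv) with $A=\{x\}$ and (ii) give $\tilde\mu(X+x)=\sum_jc_j\mu(A_j+x)$.

\smallskip
(iii) It suffices to show that every subsequence has a further subsequence along which the claim holds. Decompose each $X_k$ according to Theorem \ref{thm:decomposition}. Along a subsequence, $m$ and the signs are constant, and by the Blaschke selection theorem the bodies converge to some $K_1,\dots,K_m,L$. Then $R_\varphi=\sum_i\epsilon_i[h_{K_i}-h_L]$ almost everywhere. By \eqref{eq:extrapolation} and the continuity of $\mu$,
\[
\tilde\mu(X_k)\to\sum_i\epsilon_i\,\mu(h_{K_i}-h_L)=\tilde\mu(\varphi).
\]

\smallskip
(v) For $n=1$ the set $X$ is a finite disjoint union of convex bodies, so let $n\ge2$. We treat the two terms of \eqref{eq:smooth} separately.

Let $\mu_p(K)=\int_Kp\,dx$. Tile $\Rn$ by half-open cubes $Q=x_Q+\delta[0,1)^n$ with $\delta\le1$. By (i) and additivity, $\tilde\mu_p(Q)=\int_Qp\,dx$. If $Q$ meets $X$, write $X\cap Q=x_Q+\delta Y$. The sets $Y$ belong to a single definable family of subsets of the unit cube, and the polynomials $p_Q=p(x_Q+\delta\,\cdot)$ are locally uniformly bounded. By (iv) and (ii),
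\[
|\tilde\mu_p(X\cap Q)|=\delta^n|\tilde\mu_{p_Q}(Y)|\le C\delta^n
\]
with $C$ independent of $\delta$ and $Q$. Hence $|\tilde\mu_p(X)-\int_Xp\,dx|$ is bounded by a constant times the total volume of the cubes that meet $\partial X$. This tends to $0$ with $\delta$, since $\partial X$ is a compact null set.

Now let $\mu(K)=\int_{N(K)}\omega$. For a positively $1$-homogeneous function $h$ that is smooth away from the origin, let $N_h$ be the image of the oriented sphere under $\xi\mapsto(\nabla h(\xi),\xi)$. This is a Legendrian cycle, and $N_h=N(K)$ if $h=h_K$. By the assumption on $\omega$, the map $h\mapsto N_h(\omega)$ is a polynomial on every line. Therefore
\begin{equation}\label{eq:Nh}
\mu(h)=N_h(\omega)\quad\text{if $h=h_K-h_L$ with $h_K$ and $h_L$ smooth.}
\end{equation}

The mass of $N_h$ is bounded by the integral over $\Sn$ of the sum of the absolute values of all minors of $D^2h(\xi)|_{\xi^\perp}$. We estimate these in the spirit of \cite{PR}. Let $P,P'$ be positive semidefinite matrices. For $0\le t\le1$, every $j\times j$ minor of $P+tP'$ is bounded in absolute value by $\sigma_j(P+P')$, the $j$th elementary symmetric function of the eigenvalues. The minor is a polynomial of degree at most $j$ in $t$, so its value at $t=-1$ is bounded by a constant multiple of $\sigma_j(P+P')$. For $P=D^2h_K$ and $P'=D^2h_L$, the integral of $\sigma_j(P+P')$ is a multiple of the $j$th intrinsic volume of $K+L$. Thus the mass and the support of $N_h$ stay bounded as long as $K$ and $L$ do.

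For arbitrary $h=h_K-h_L$, approximate $K$ and $L$ by bodies with smooth support functions. By the Federer--Fleming compactness theorem, a subsequence of the corresponding cycles converges to a Legendrian cycle $T_h$. By \eqref{eq:Nh} and \eqref{eq:extrapolation}, $T_h(\omega)=\mu(h)$. The gradients of the approximating support functions converge boundedly almost everywhere, so
\[
T_h(\psi\,\pi^*d\xi)=\int_{\Sn}\psi(\nabla h(\xi),\xi)\,d\xi
\]
for all smooth functions $\psi$. This means that, for almost all $\xi$, the slice $\langle T_h,\pi,\xi\rangle$ is the unit mass at $(\nabla h(\xi),\xi)$. As $\langle\xi,\nabla h(\xi)\rangle=h(\xi)$, it gives weight $[h](\xi,t)$ to the set where $\langle\xi,x\rangle\ge t$.

If $R_X=\sum_i\epsilon_i[h_i]$, then Theorem \ref{thm:Fu} yields $N(X)=\sum_i\epsilon_iT_{h_i}$. We conclude that $\int_{N(X)}\omega=\sum_i\epsilon_i\mu(h_i)=\tilde\mu(X)$.
\end{proof}

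\begin{proof}[Proof of Theorem \ref{thm:functions}]
Let $\Gamma=\fconvf$. Given $f\in\DC(U)$, choose $f_0\in\Gamma-\Gamma$ that agrees with $f$ near the compact set $\supp Z$, and put $\tilde Z(f)=Z(f_0)$. By \eqref{eq:extrapolation} and Theorem \ref{thm:support}, this is independent of $f_0$. Lemma \ref{lem:lattice} shows that $\tilde Z$ has the three required properties and is a valuation, and \eqref{eq:extrapolation} shows that it is polynomial of degree at most $d$. Any map with the three properties agrees with $\tilde Z$ at $(f_0+tu)|_U$ for $t\ge1$, where $u,f_0+u\in\Gamma$. It then agrees with $\tilde Z$ at $f_0|_U$, and therefore at $f$.

(a) A compact subset of $U$ lies in a finite union of closed cubes in $U$. On this union $f$ is definable and Lipschitz. Extend it by \eqref{eq:McShane} and apply Theorem \ref{thm:DC}.

(b) If $f=g_1-g_2$ on $A$ with $g_1,g_2\in\Gamma$, then $\int\phi f\,dx=Z_\phi(g_1)-Z_\phi(g_2)$, which is continuous in $Z_\phi$. Conversely, continuity means that there is a compact set $\mathcal G\subset\Gamma$ with
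\[
\Big|\int\phi f\,dx\Big|\le\sup_{g\in\mathcal G}\Big|\int\phi g\,dx\Big|\quad\text{whenever }\supp\phi\subset A.
\]
We may enlarge $\mathcal G$ to the set of all $g\in\Gamma$ with $|g(x)|\le C_j$ for $|x|\le j$, $j=1,2,\dots$, for suitable constants $C_j$. This set is compact and convex and contains $0$. The restrictions of the elements of $\mathcal G-\mathcal G$ to the interior of $A$ form a weakly compact, convex, symmetric set of distributions. By the Hahn--Banach theorem, it contains the restriction of $f$. Since every compact subset of $U$ lies in the interior of another one, $f\in\DC(U)$.
\end{proof}

\section{Obstructions to further extensions}\label{sec:sharp}

In both parts of Theorem \ref{thm:sharp}, it suffices to find smooth valuations that are uniformly bounded on each bounded subset of $\Kn$ and whose values on $X$ are unbounded. Dividing by these values then gives the required sequence.

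\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$, and zero on $[1,\infty)$. For $0<\delta<1$, let $\mu_\delta$ be the smooth valuation that is given on domains with outer unit normal $\nu$ by
\[
\mu_\delta(K)=\delta^{1-n}\int_{\partial K}\eta\big(|x+\nu(x)|/\delta\big)\,d\mathcal H^{n-1}(x).
\]
Let $K$ be convex with interior points, and suppose that the integrand is non-zero at $x$ and $x'$. Then
\[
0\le\langle\nu(x)-\nu(x'),x-x'\rangle\le2\delta|x-x'|-|x-x'|^2 .
\]
So the integrand vanishes outside a ball of radius $2\delta$. The part of $\partial K$ in this ball has at most the area of its boundary sphere. Hence $\mu_\delta$ is bounded independently of $\delta$ on these bodies, and by continuity on all of $\Kn$. On the inner boundary of $X$ we have $\nu(x)=-x$, so $\mu_\delta(X)=\delta^{1-n}\mathcal H^{n-1}(\Sn)\to\infty$ as $\delta\to0$.
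\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
Put $m=n-1\ge2$. Let $\phi\in C_c^\infty(\R^m\setminus\{0\})$ be orthogonal to all affine functions. For $s>0$ set
\[
\phi_s(p)=s^{-n}\phi(p/s),\qquad\mu_s(K)=\int_{\R^m}h_K(p,-1)\phi_s(p)\,dp .
\]
Use $p$ as a coordinate for the unit normal in direction $(p,-1)$. Then $\mu_s$ is the integral over $N(K)$ of the suitably oriented form $\langle x,(p,-1)\rangle\phi_s(p)\,dp$. The vector-valued form $(p,-1)\phi_s(p)\,dp$ has integral zero and thus a compactly supported primitive. Integration by parts therefore replaces our form by a translation invariant one, and $\mu_s\in\Val^\infty(\Rn)$. For $K$ in the unit ball,
\[
|\mu_s(K)|=\Big|\int\frac{h_K(sp,-1)-h_K(0,-1)}{s}\,\phi(p)\,dp\Big|\le\int|p|\,|\phi(p)|\,dp .
\]
Since $\mu_s$ is $1$-homogeneous, these valuations are uniformly bounded on bounded sets. If a smooth domain locally lies above the graph of a function $u$, this part of its boundary contributes
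\begin{equation}\label{eq:graph}
\int\big(\langle z,\nabla u\rangle-u\big)\,\phi_s(\nabla u)\det D^2u\,dz
\end{equation}
to the value of $\mu_s$.

Fix a non-zero smooth function $g(z)=\gamma(|z|)$ on $\R^m$, supported in the unit ball, with $\gamma$ non-increasing. By Stokes' theorem, $\int\psi(\nabla g)\det D^2g\,dz=0$ for every smooth $\psi$. By the area formula,
\[
I(\psi)\coloneqq\int\big(\langle z,\nabla g\rangle-g\big)\,\psi(\nabla g)\det D^2g\,dz=\int G\psi\,dp
\]
for an integrable function $G$ with compact support. Polar coordinates and two integrations by parts give
\[
\frac{I(1)}{\mathcal H^{m-1}(\mathbb S^{m-1})}=\int_0^1(r\gamma'-\gamma)\gamma''(\gamma')^{m-1}\,dr=\frac1{m(m+1)}\int_0^1(\gamma')^{m+1}\,dr\ne0 .
\]
So $G$ does not agree almost everywhere with an affine function, and we can choose $\phi$ as above with $I(\phi)\ne0$. Put $J(r)=r^nI(\phi(r\,\cdot))$. Then $J(1)\ne0$. Since $\phi$ vanishes near the origin, there is $r_0\in(0,1)$ with $J(r)=0$ for $r\le r_0$.

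For a bump $u(z)=\sigma\delta\,g((z-z_0)/\delta)$ with $\sigma,\delta>0$, the integral \eqref{eq:graph} equals
\[
\delta J(\sigma/s),
\]
because the term containing $z_0$ vanishes by Stokes' theorem. In particular, its value at $s=\sigma$ does not depend on the height of the bump.

Let $K_0$ be a convex body with $C^\infty$ boundary whose bottom face contains an $m$-dimensional cube in $\R^m\times\{0\}$. We obtain $X$ by replacing this cube with the graph of a sum of low bumps with disjoint supports. If $J$ is unbounded, a single bump suffices.

Otherwise let $|J|\le C$. Choose pairwise disjoint cubes $Q_1,Q_2,\dots$ in a compact part of the relative interior of the given cube. Inductively, place $N_j$ disjoint balls of radius $\delta_j$ in $Q_j$ such that
\[
N_j\delta_j|J(1)|\ge j+C\sum_{i<j}N_i\delta_i .
\]
This is possible because $N_j$ can be taken of order $\delta_j^{-m}$ and $m\ge2$. On each of these balls put a bump with parameters $\delta_j$ and $\sigma_j$. Choose $\sigma_j\le r_0\sigma_{j-1}$ so small that the sum of the bumps in $Q_j$ has $C^j$ norm at most $2^{-j}\varepsilon$, for a small fixed $\varepsilon>0$. The sum of all bumps is then smooth, and $X$ is a compact domain with $C^\infty$ boundary. The bumps in $Q_i$ with $i>j$ do not contribute to $\mu_{\sigma_j}$, so
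\[
|\mu_{\sigma_j}(X)-\mu_{\sigma_j}(K_0)|=\Big|\sum_{i\le j}N_i\delta_iJ(\sigma_i/\sigma_j)\Big|\ge j.
\]
As $\mu_{\sigma_j}(K_0)$ is bounded, the proof is complete.
\end{proof}

\section{Valuations that are polynomial under epi-translations}\label{sec:dual}

The Fenchel--Legendre transform turns the addition of affine functions into translations of the epi-graph; see \cite[Section 7]{KU}. It does not map arbitrary differences of convex functions to functions in a useful way, so Theorem \ref{thm:functions} cannot simply be dualized. Theorem \ref{thm:sets} provides a substitute, in which the functions need not even be continuous.

Let $\fconvcd$ be the space of proper lower semicontinuous convex functions with compact domain, with the topology of epi-convergence. Let $\mathcal F$ be the lattice of all definable functions $u:\Rn\to\R\cup\{\infty\}$ such that $\dom u=\{u<\infty\}$ is bounded and $u$ is bounded on it.

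\begin{theorem}\label{thm:dual}
Let $V$ be a Hausdorff topological vector space, and let $Z:\fconvcd\to V$ be a continuous valuation that is polynomial of degree at most $d$ under epi-translations. Then there is a valuation $\tilde Z:\mathcal F\to V$, polynomial of degree at most $d$ under epi-translations, that agrees with $Z$ on $\mathcal F\cap\fconvcd$.
\end{theorem}
\begin{proof}
For $K\in\mathcal K^{n+1}$ put $\lfloor K\rfloor(x)=\inf\{t:(x,t)\in K\}$. Then $\mu(K)=Z(\lfloor K\rfloor)$ defines an element of $\PVal_d(\R^{n+1},V)$; see \cite[Lemma 2.15 and Section 7]{KU}. For $u\in\mathcal F$ and an upper bound $b$ of $u$ on its domain, set
\[
X_{u,b}=\{(x,t):u(x)\le t\le b\},\qquad\tilde Z(u)=\tilde\mu(X_{u,b}).
\]
To see that this does not depend on $b$, let $s>0$, $I=\{0\}\times[0,s]$, and $\psi=\one_{\dom u\times\{b\}}$. Then
\[
\one_{X_{u,b+s}}-\one_{X_{u,b}}=\psi*\one_I-\psi .
\]
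Since $\mu(K+I)=\mu(K)$ for all $K$, Theorem \ref{thm:sets}(iv) shows that $\tilde\mu$ vanishes on the right-hand side.

For large $b$ we have $X_{u\vee v,b}=X_{u,b}\cap X_{v,b}$ and $X_{u\wedge v,b}=X_{u,b}\cup X_{v,b}$, so $\tilde Z$ is a valuation. If $u\in\mathcal F\cap\fconvcd$, then $X_{u,b}$ is a definable convex body with $\lfloor X_{u,b}\rfloor=u$. The remaining claims now follow from Theorem \ref{thm:sets}(i).
\end{proof}

In particular, the functional intrinsic volumes of Colesanti, Ludwig, and Mussnig \cite{CLM}, including those with singular densities, extend to all bounded semialgebraic functions with bounded domain.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Alesker01} S.~Alesker, \emph{Description of translation invariant valuations on convex sets with solution of P.~McMullen's conjecture}, Geom. Funct. Anal. 11 (2001), 244--272.

\bibitem{Alesker06} S.~Alesker, \emph{Theory of valuations on manifolds, II}, Adv. Math. 207 (2006), 420--454.

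\bibitem{Alexandrov} A.~D. Alexandrov, \emph{On surfaces represented as the difference of convex functions}, Izv. Akad. Nauk Kazakh. SSR Ser. Mat. Mekh. 3 (1949), 3--20.

\bibitem{Bernig} A.~Bernig, \emph{The normal cycle of a compact definable set}, Israel J. Math. 159 (2007), 373--411.

\bibitem{BL} A.~Bernig and V.~Lebovici, \emph{Operations on constructible functions and generalized valuations}, arXiv:2603.15303.

\bibitem{Brocker} L.~Br\"ocker, \emph{Euler integration and Euler multiplication}, Adv. Geom. 5 (2005), 145--169.

\bibitem{CEH} D.~Cohen-Steiner, H.~Edelsbrunner, and J.~Harer, \emph{Stability of persistence diagrams}, Discrete Comput. Geom. 37 (2007), 103--120.

\bibitem{CLM} A.~Colesanti, M.~Ludwig, and F.~Mussnig, \emph{The Hadwiger theorem on convex functions, I}, Geom. Funct. Anal. 34 (2024), 1839--1898.

\bibitem{CLR} G.~Comte, J.-M. Lion, and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000), 884--888.

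\bibitem{vdD} L.~van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{vdDM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996), 497--540.

\bibitem{Fu} J.~H.~G. Fu, \emph{Curvature measures of subanalytic sets}, Amer. J. Math. 116 (1994), 819--880.

\bibitem{GW} P.~Goodey and W.~Weil, \emph{Distributions and valuations}, Proc. London Math. Soc. 49 (1984), 504--516.

\bibitem{Groemer} H.~Groemer, \emph{On the extension of additive functionals on classes of convex sets}, Pacific J. Math. 75 (1978), 397--410.

\bibitem{Hartman} P.~Hartman, \emph{On functions representable as a difference of convex functions}, Pacific J. Math. 9 (1959), 707--713.

\bibitem{HK} G.~C. Hofst\"atter and J.~Knoerr, \emph{Localization of valuations and Alesker's irreducibility theorem}, arXiv:2510.25698.

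\bibitem{KnoerrZonal} J.~Knoerr, \emph{Zonal valuations on convex bodies}, arXiv:2409.01897.

\bibitem{KnoerrLocal} J.~Knoerr, \emph{Integral representation of polynomial local functionals on convex functions}, arXiv:2604.24485.

\bibitem{KU} J.~Knoerr and J.~Ulivelli, \emph{Polynomial valuations on convex functions and their maximal extensions}, arXiv preprint, August 2024.

\bibitem{Kurdyka} K.~Kurdyka, \emph{On a subanalytic stratification satisfying a Whitney property with exponent 1}, in: Real Algebraic Geometry (Rennes, 1991), Lecture Notes in Math. 1524, Springer, 1992, 316--322.

\bibitem{KP} K.~Kurdyka and A.~Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. 43 (2006), 137--177.

\bibitem{PR} D.~Pokorn\'y and J.~Rataj, \emph{Normal cycles and curvature measures of sets with d.c. boundary}, Adv. Math. 248 (2013), 963--985.

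\bibitem{PK} A.~V. Pukhlikov and A.~G. Khovanski\u{\i}, \emph{Finitely additive measures of virtual polyhedra}, Algebra i Analiz 4 (1992), no.~2, 161--185.

\bibitem{Schapira} P.~Schapira, \emph{Tomography of constructible functions}, in: Applied Algebra, Algebraic Algorithms and Error-Correcting Codes, Lecture Notes in Comput. Sci. 948, Springer, 1995, 427--435.

\bibitem{Schneider} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{VZ} L.~Vesel\'y and L.~Zaj\'i\v cek, \emph{Delta-convex mappings between Banach spaces and applications}, Dissertationes Math. 289 (1989).

\bibitem{Zahle} M.~Z\"ahle, \emph{Integral and current representation of Federer's curvature measures}, Arch. Math. 46 (1986), 557--567.

\end{thebibliography}
}

\end{document}
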